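\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\cu}{{\cup}}
\newcommand{\ca}{{\cap}}

\begin{document}

\title{Module categories over $SL_q(2)$ and hyperfinite subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every real number $\lambda\ge 8$ is the index of an irreducible subfactor of the hyperfinite II$_1$ factor, and that the subfactor can be chosen with principal graph $A_\infty$. The construction uses approximate endofunctors of the module category over quantum $SL(2)$ attached to a graph.
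\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be the hyperfinite factor of type II$_1$. By a theorem of Jones \cite{J1}, the finite indices of subfactors $N\subset R$ fill the set $\{4\cos^2(\pi/n):n\ge 3\}\cup[4,\infty)$. The subfactors with which he fills the interval $(4,\infty)$ are reducible, that is, $N'\cap R\ne\BC$, and he asked which indices are attained by irreducible subfactors. If $R$ is replaced by a suitable non-hyperfinite factor, then every $\lambda>4$ is attained \cite{P1}, \cite{PS}. For $R$ itself, examples have been obtained from groups, Hecke algebras and commuting squares (see \cite{W}, \cite{GHJ}, \cite{S}, \cite{B}, \cite{BiC}). To our knowledge, they account for only countably many values of the index. We refer to \cite{P3} for the history of the problem and for its conjectural relation to the squared norms of graphs.

In this paper we prove that \emph{every real number $\lambda\ge 8$ is the index of an irreducible subfactor of $R$} (Theorem \ref{subfactor}). Moreover, the subfactor has principal graph $A_\infty$. Thus the bimodules which it generates form the even part of the category $\cC_q$ of representations of $SL_q(2)$, where $(q+q^{-1})^2=\lambda$. The interval $4<\lambda<8$ is not treated here.

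Our starting point is the description of module categories over $\cC_q$ by graphs, due to Etingof and Ostrik \cite{EO}. A unitary functor between two such module categories is a biunitary connection in the sense of Ocneanu, and by iterating connections one obtains hyperfinite subfactors (see \cite{EK}). The difficulty is that the equation for a connection is very hard to solve. We show that it can be solved \emph{approximately}, with coefficients in $R$, for every graph having a positive $\ell^2$ eigenvector with eigenvalue $\delta\ge 2\sqrt2$. We then show that approximate solutions with summable errors are enough to produce a subfactor.

The approximate solutions are found by a variational argument. We minimize the error over the unitaries with coefficients in an ultrapower $R^\omega$ whose moments are linear combinations of Temperley--Lieb diagrams. If the minimum were positive, a deformation built from Jones--Wenzl projectors and a free circular system would decrease it.

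Several ingredients come from earlier work. The action of diagrams on paths is the graph planar algebra of \cite{J2}, and free Gaussian variables attached to a graph were used in \cite{GJS}. Searching for Hadamard matrices among the local maxima of a functional on the unitary group was proposed in \cite{BN}. For the Haar state of a free orthogonal quantum group, the linearized equation is governed by the edge reversing operator of the quantum Cayley tree \cite{Ve}, \cite{BV}, and our test vectors are modeled on the shift which this operator contains.

\section{Biunitarity equation}

\subsection{Quantum $SL(2)$}
Fix a real number $\delta>2$ and define $q\in(-1,0)$ by $-q-q^{-1}=\delta$. Let $T(k,l)$ be the span of the Temperley--Lieb diagrams from $k$ points to $l$ points, a closed loop having the value $\delta$. This is the space of morphisms between the $k$-th and $l$-th tensor powers of the two dimensional object of $\cC_q$. Let $\cu_n\in T(0,2n)$ be the diagram of $n$ nested arcs, let $\ca_n=\cu_n^*$, and put $\cu=\cu_1$, $\ca=\ca_1$. Closing all strands gives a trace $\tr$ on $T(k,k)$. It does not matter whether the strands are closed on the left or on the right.

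Let $f_n\in T(n,n)$ be the Jones--Wenzl projector and $D_n=\tr f_n$. We use the following standard facts, see e.g. \cite[Chapter XII]{T}. One has $D_0=1$, $D_1=\delta$, $D_{n+1}=\delta D_n-D_{n-1}$, whence
\begin{equation}\label{D}
D_{n-1}/D_n<|q|,\qquad D_{n-1}D_{n+1}=D_n^2-1 .
\end{equation}
The projector $f_n$ is self-adjoint, is invariant under rotation by $180^\circ$, and absorbs $1\ot f_{n-1}$ and $f_{n-1}\ot1$. One has $T(n,n)f_n=\BC f_n$, and $f_nT(m,n)f_m=0$ for $m\ne n$. Closing the first or the last strand of $f_n$ gives $(D_n/D_{n-1})f_{n-1}$. Finally, Wenzl's recursion says that
\begin{equation}\label{wenzl}
1\ot f_n=f_{n+1}+\iota\iota^*,\qquad \iota^*\iota=f_{n-1},
\end{equation}
where $\iota=(D_{n-1}/D_n)^{1/2}(1\ot f_n)(\cu\ot1)\in T(n-1,n+1)$.

\subsection{Graphs}
A graph consists of a countable set $I$ of vertices and a set of oriented edges with an orientation reversing involution $e\mapsto\bar e$. A loop is allowed to satisfy $\bar e=e$. The start and the end of a path $\alpha$ are denoted by $s\alpha$ and $t\alpha$, and the reversed path by $\bar\alpha$.

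\begin{definition}
A \emph{$\delta$-graph} is a graph together with positive numbers $d_i$, $i\in I$, such that
$$\sum_{i\in I}d_i^2=1,\qquad \sum_{se=i}d_{te}=\delta d_i\quad\text{for all }i\in I.$$
\end{definition}

Put $w(\alpha)=d_{t\alpha}/d_{s\alpha}$. For an edge $e$ we have $\delta^{-1}\le w(e)\le\delta$, so all valencies are at most $\delta^2$.

\begin{lemma}\label{graph}
A $\delta$-graph exists for every $\delta\ge2\sqrt2$.
\end{lemma}

\begin{proof}
We grow a rooted tree with loops, starting with $d=1$ at the root. For a vertex $i$ let $b_i$ be the value of $d$ at its parent divided by $d_i$, with $b_i=0$ at the root. Suppose that $b_i\le 30/13$. Then $\delta-b_i>1/2$, so we can attach $l\ge0$ loops $e=\bar e$ at $i$ in such a way that $r=\delta-b_i-l$ lies in $[0.5,1.5)$. Let $m=1,2,3$ according as $r$ lies in $[0.5,0.9)$, $[0.9,1.3)$, $[1.3,1.5)$. Give $i$ exactly $m$ children $j$, with $d_j=rd_i/m$. Then the eigenvalue equation holds at $i$, and $b_j=m/r\le30/13$, so we can continue. The sum of $d_j^2$ over the children is $r^2d_i^2/m\le0.85\,d_i^2$. Hence $\sum d_i^2<\infty$, and it remains to normalize.
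\end{proof}

Fix a $\delta$-graph. We multiply $I\times I$-graded Hilbert spaces by the rule $(XY)_{ij}=\bigoplus_kX_{ik}\ot Y_{kj}$. Let $V_{ij}$ have the edges from $i$ to $j$ as an orthonormal basis, so that the paths of length $k$ form a basis of $V^k$. The map
$$\cu:\ i\mapsto\sum_{se=i}\sqrt{w(e)}\;e\bar e$$
and its adjoint satisfy the zigzag relations, and $\ca\cu=\delta$. Hence each $\sigma\in T(k,l)$ acts as a graded map $V^k\to V^l$, with a matrix $(\sigma_{\alpha\alpha'})$ which is real if $\sigma$ is a diagram. This is the module category attached in \cite{EO} to a positive eigenvector; see \cite{DY} for infinite graphs.

Let $Y$ be a graded Hilbert module over a tracial von Neumann algebra $M$, possibly $M=\BC$. For a graded endomorphism $z$ of $Y$ we put
$$\Tr z=\sum_{i,j}d_id_j\Tr_M(z_{ij}),$$
where $\Tr_M$ is the trace giving the von Neumann dimension. If $Y$ begins or ends with a factor $V$, then closing the corresponding strand of $z$ does not change $\Tr z$. In particular, $\Tr=\tr$ on $T(k,k)$, and so diagrams act faithfully. We write $(x,y)=\Tr(y^*x)$ and $\|x\|=(x,x)^{1/2}$. The word ``bounded'' will always refer to the operator norm.

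\subsection{Arrays}
Let $\omega$ be a free ultrafilter on $\mathbb N$. A von Neumann algebra $M$ with separable predual and a faithful normal tracial state $\tau$ is called \emph{embeddable} if it admits a trace preserving embedding into $R^\omega$. We use two standard facts. First, if $M$ is embeddable then so is the free product $M*L(F_\infty)$, see \cite{P2}. Second, a limit in $*$-moments of countable families of contractions in embeddable algebras generates an embeddable algebra, by a diagonal argument.

Let $M$ be embeddable, and choose projections $p_{ij}\in M$, not necessarily orthogonal, with $\tau(p_{ij})=d_id_j$. The spaces $W_{ij}=p_{ij}L^2(M)$ form a graded right $M$-module $W$. Tensoring with $1_W$ on either side preserves $\Tr$.

\begin{definition}
An \emph{array} of degree $(k,l)$ over $M$ is a bounded graded $M$-linear map $x:V^kW\to WV^l$.
\end{definition}

The $(i,j)$ component of $x$ is a finite matrix
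$$\bigoplus_{s\alpha=i}W_{t\alpha,j}\longrightarrow\bigoplus_{t\beta=j}W_{i,s\beta}.$$
Thus an array is a uniformly bounded collection of entries $x_{\alpha\beta}\in p_{s\alpha,s\beta}Mp_{t\alpha,t\beta}$, indexed by the paths $\alpha$ of length $k$ and $\beta$ of length $l$, and
$$(x,y)=\sum_{\alpha,\beta}d_{s\alpha}d_{t\beta}\,\tau(x_{\alpha\beta}y_{\alpha\beta}^*).$$
We omit $1_W$ from the notation when composing arrays with maps between powers of $V$.

We need three operations on arrays. The \emph{product} $x\ot y=(x\ot1)(1\ot y)$ and the \emph{conjugate} $\bar x$ are given by
$$(x\ot y)_{\alpha\alpha',\beta\beta'}=x_{\alpha\beta}\,y_{\alpha'\beta'},\qquad
\bar x_{\bar\alpha\bar\beta}=\sqrt{w(\beta)/w(\alpha)}\;x_{\alpha\beta}^* .$$
For $\sigma\in T(k,k')$ and $\sigma'\in T(l,l')$ we put
$$\big((\sigma\boxtimes\sigma')x\big)_{\alpha\beta}=\sum_{\alpha',\beta'}\sigma_{\alpha\alpha'}\sigma'_{\beta\beta'}x_{\alpha'\beta'} .$$
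The symbol $\boxtimes$ stands for the tensor product over $\BC$, while $\ot$ between diagrams means juxtaposition. Conjugation turns the action of a pair of diagrams into the action of their mirror images, and
\begin{equation}\label{bar}
\bar{\bar x}=x,\qquad\overline{x\ot y}=\bar y\ot\bar x,\qquad(x,\bar y)=(y,\bar x).
\end{equation}

Compositions can be expressed through these operations. If $y$ has degree $(k,l)$, then
\begin{equation}\label{triple}
xy^*z=\big((\ca_k\ot1)\boxtimes(1\ot\ca_l)\big)(x\ot\bar y\ot z),
\end{equation}
since both sides have the entries $\sum_{\gamma,\eta}x_{\gamma\beta}y_{\gamma\eta}^*z_{\alpha\eta}$. The same formula with additional through strands gives $(xy^*\ot1)z$ and $x(1\ot y^*z)$. For $a$ of degree $(1,1)$ we also have
\begin{equation}\label{frob}
\begin{aligned}
\big(a\ot x,\,(\cu\ot1)y(\ca\ot1)\big)&=(x,\bar a\ot y),\\
\big(x\ot a,\,(1\ot\cu)y(1\ot\ca)\big)&=(x,y\ot\bar a),
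\end{aligned}
\end{equation}
\begin{equation}\label{cup}
(a\ot a)\cu=(a\bar a^*\ot1)\cu .
\end{equation}
These identities are checked by writing out the entries. For instance, both sides of the first one equal
$$\sum d_{se}d_{t\beta}\sqrt{w(e)w(f)}\;\tau(a_{ef}\,x_{\bar e\alpha,\bar f\beta}\,y_{\alpha\beta}^*).$$

\subsection{Regular sets}
The \emph{mean} of an array $x$ of degree $(k,l)$ is the function
$$\langle x\rangle_{\alpha\beta}=\tau(x_{\alpha\beta})/(d_{s\alpha}d_{s\beta})$$
on pairs of closed paths. Elements of $T(0,k)\boxtimes T(0,l)$ are also functions on such pairs.

\begin{definition}
A set $\cS$ of arrays is \emph{regular} if the mean of every product of members of $\cS$ and their conjugates lies in $T(0,k)\boxtimes T(0,l)$, where $(k,l)$ is the degree of the product. An array $a$ is regular if the set $\{a\}$ is.
\end{definition}

Let $x,y$ belong to a regular set and have degrees $(k,l)$, $(k',l')$. Every element of $T(0,k+k')$ has the form $(\sigma\ot1)\cu_{k'}$, and its value on $\alpha\bar\alpha'$ is $\sqrt{w(\alpha)}\sigma_{\alpha\alpha'}$. Applying this to $\langle x\ot\bar y\rangle$, we find a unique element
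$$\langle x,y\rangle=\sum_r\sigma_r\boxtimes\sigma_r'\in T(k',k)\boxtimes T(l',l)$$
such that
\begin{equation}\label{schur}
\tau(x_{\alpha\beta}\,y_{\alpha'\beta'}^*)=d_{t\alpha}d_{s\beta}\sum_r(\sigma_r)_{\alpha\alpha'}(\sigma'_r)_{\beta\beta'}
\end{equation}
whenever $\alpha'$ has the same start and end as $\alpha$, and $\beta'$ the same as $\beta$. It follows that $\langle Sx,S'y\rangle=S\langle x,y\rangle S'^*$ for pairs of diagrams $S,S'$. If the degrees of $x$ and $y$ agree, then $(x,y)=(\tr\boxtimes\tr)\langle x,y\rangle$.

Let $\xi_{\alpha\beta}\in M*L(F_\infty)$ be a standard free circular system which is free from $M$ and is indexed by the pairs of paths of length $n$. The \emph{circular array} of degree $(n,n)$ is defined by
$$c_{\alpha\beta}=(d_{s\alpha}d_{t\beta})^{-1/2}\,p_{s\alpha,s\beta}\,\xi_{\alpha\beta}\,p_{t\alpha,t\beta}.$$
It is bounded, because the operator norm of $p\xi_{\alpha\beta}p'$ is at most $\tau(p)^{1/2}+\tau(p')^{1/2}$.

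We say that an array $x$ of degree $(n,n)$ has \emph{type $n$} if $x=f_nxf_n$. It is a \emph{unitary of type $n$} if $x^*x=f_n$ and $xx^*=f_n$.

\begin{lemma}\label{closure}
Let $\cS$ be a regular set.

{\em (i)} The set $\cS$ stays regular when one adds to it $1_W$, products, conjugates, linear combinations, images under diagrams, and entrywise $L^2$-limits of bounded sequences.

{\em (ii)} The set $\cS$ stays regular when one adds a circular array.

{\em (iii)} Let $x\in\cS$ have type $n$. After enlarging $M$, one can add to $\cS$ a unitary $u$ of type $n$ with $x=u|x|$ so that $\cS$ stays regular.
\end{lemma}

\begin{proof}
(i) Taking the mean commutes with the action of diagrams. The space $T(0,k)\boxtimes T(0,l)$ is finite dimensional, and so it is closed under pointwise limits.

(ii) The trace of a word in the $\xi_{\alpha\beta}$, their adjoints and elements of $M$ is a sum over the noncrossing pairings which match each $\xi_{\alpha\beta}$ with a copy of its adjoint. The term of a pairing is found by repeatedly replacing an innermost $\xi b\xi^*$ or $\xi^*b\xi$ by $\tau(b)$, see \cite[Lecture 14]{NS}. Let $y$ be obtained from $\cS$ by the operations in (i). The replacement turns both $c\ot y\ot\bar c$ and $\bar c\ot y\ot c$ into the array whose only nonzero entries are
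$$\sqrt{w(\alpha)w(\beta)}\,\langle y\rangle_{\gamma\eta}\,p_{s\alpha,s\beta}\quad\text{in the places }(\alpha\gamma\bar\alpha,\ \beta\eta\bar\beta).$$
This is the image of $1_W$ under the diagrams of $\langle y\rangle$, each surrounded by $n$ arcs. By (i) and induction, every pairing contributes a combination of pairs of diagrams to the mean.

(iii) The polar part $v$ of $x$ is the limit of $x(x^*x+\eps)^{-1/2}$ as $\eps\to0$, so it can be added by (i) and \eqref{triple}. Put $p=f_n-v^*v$ and $p'=f_n-vv^*$, and let $c$ be a circular array of degree $(n,n)$. The matrix of ranks of the components of $f_n$ is symmetric and has the eigenvector $(d_i)$ with eigenvalue $D_n$. Hence the $(i,j)$ components of $f_n\ot1_W$ and $1_W\ot f_n$ both have trace $D_nd_id_j$, and so the $(i,j)$ components of $p$ and $p'$ have equal traces.

A square matrix whose entries form a circular system free from $M$ is a circular element free from the matrices over $M$. Its compression between two projections of equal trace has quarter-circular singular values, so it has neither kernel nor cokernel, see \cite{NS}. Therefore the polar part $v'$ of $p'cp$ has source $p$ and range $p'$. Take $u=v+v'$.
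\end{proof}

From now on we enlarge $M$ and $\cS$ as in this lemma without further comment.

\subsection{The equation}
Let $a:VW\to WV$ be a unitary array. The \emph{biunitarity equation} is
\begin{equation}\label{main}
a=\bar a .
\end{equation}
By \eqref{cup} it says that $a$ is compatible with $\cu$, that is, the pair $(W,a)$ defines a module functor with coefficients in $M$. The results of the paper are the following two theorems.

\begin{theorem}\label{solution}
For every $\delta$-graph with $\delta\ge2\sqrt2$, equation \eqref{main} has a regular unitary solution over an embeddable algebra.
\end{theorem}

\begin{theorem}\label{subfactor}
For every real $\lambda\ge8$ there exists an inclusion $M_0\subset M_1$ of hyperfinite {\em II}$_1$ factors of index $\lambda$ whose Jones tower $M_0\subset M_1\subset M_2\subset\cdots$ has the following property: for all $k$, the algebra $M_0'\cap M_k$ is generated by $1$ and the Jones projections $e_1,\dots,e_{k-1}$. In particular, $M_0'\cap M_1=\BC$.
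\end{theorem}

\section{Solutions of the biunitarity equation}

In this section $a$ is a regular unitary array of degree $(1,1)$. Such arrays exist, by Lemma \ref{closure} (iii) with $x=0$. We have $\|a\|^2=\|\bar a\|^2=\delta$. Put
$$\mu=\mu(a)=\delta^{-1}\re(a,\bar a)\in[-1,1].$$
Then $\|a-\bar a\|^2=2\delta(1-\mu)$, so equation \eqref{main} means that $\mu=1$.

\subsection{Fusion}
An exact solution gives unitaries $f_na^{\ot n}$ of all types $n$. The next proposition provides substitutes for them when $a$ is not a solution. The point is that the error does not grow with $n$.

\begin{proposition}\label{fusion}
For every $L$ there is a regular set containing $a$ and unitaries $x_n,y_n$ of type $n$, $0\le n\le L$, with the following property. For $1\le n\le L$ the numbers
$$\mu_n=(a\ot x_{n-1},x_n)/D_n,\qquad\mu_n'=(y_{n-1}\ot a,y_n)/D_n$$
are real and are not less than $1-\dfrac{q^2}{(1-|q|)^2}\,(1-\mu)$.
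\end{proposition}

\begin{proof}
Put $x_0=1_W$ and $x_1=a$. Suppose that $x_n$ is constructed, where $n\ge1$. The array $Y=a\ot x_n$ satisfies $Y^*Y=1\ot f_n$ and $YY^*=1\ot f_n$. In the notation of \eqref{wenzl}, let
$$A=f_{n+1}Yf_{n+1},\qquad B=\iota^*Yf_{n+1},\qquad C=\iota^*Y\iota .$$
Using Lemma \ref{closure} (iii), choose a unitary $x_{n+1}$ of type $n+1$ with $A=x_{n+1}|A|$. Then $D_{n+1}\mu_{n+1}=\Tr|A|$, so $\mu_{n+1}$ is real.

By \eqref{wenzl} we have $A^*A+B^*B=f_{n+1}$ and $CC^*+BB^*=f_{n-1}$. With $\phi(r)=1-\sqrt{1-r}$ this gives
$$D_{n+1}-\Tr|A|=\Tr\phi(B^*B)=\Tr\phi(BB^*)=D_{n-1}-\Tr|C^*| .$$
Since $x_{n-1}$ is a contraction, \eqref{frob} gives
$$\Tr|C^*|\ge\re(C,x_{n-1})=\frac{D_{n-1}}{D_n}\re(x_n,\bar a\ot x_{n-1}).$$
Therefore
\begin{equation}\label{step}
1-\mu_{n+1}\le\frac{D_{n-1}}{D_{n+1}}\Big(1-D_n^{-1}\re(x_n,\bar a\ot x_{n-1})\Big).
\end{equation}

For any array $b$ of degree $(1,1)$, closing the last $n-1$ strands of $f_n$ shows that
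\begin{equation}\label{norm}
\|f_n(b\ot x_{n-1})\|^2=\Tr\big(f_n(bb^*\ot f_{n-1})\big)=D_n\delta^{-1}\|b\|^2 .
\end{equation}
So the three arrays $x_n$, $f_n(a\ot x_{n-1})$, $f_n(\bar a\ot x_{n-1})$ become unit vectors after division by $D_n^{1/2}$. The distance between the first and the second of these vectors is $\ell_n=\sqrt{2(1-\mu_n)}$. The distance between the second and the third is $\eps=\sqrt{2(1-\mu)}$, by \eqref{norm} with $b=a-\bar a$. The bracket in \eqref{step} is half the squared distance between the first and the third. Thus \eqref{D} and the triangle inequality give
$$\ell_{n+1}\le|q|(\ell_n+\eps).$$
Since $\ell_1=0$, we get $\ell_n\le|q|\eps/(1-|q|)$ for all $n$. This is the required bound on $\mu_n$.

The arrays $y_n$ are constructed in the same way from $Y=y_n\ot a$. One uses the mirror image of \eqref{wenzl}, the second identity in \eqref{frob}, and the equality $\|(y_{n-1}\ot b)f_n\|^2=D_n\delta^{-1}\|b\|^2$.
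\end{proof}

\subsection{Test vectors}
Let $\cS$ be a regular set over $M$, and let $c$ be a circular array of degree $(1,1)$ over $M*L(F_\infty)$. For $x,y\in\cS$ of degree $(n,n)$, $n\ge1$, define an array of degree $(1,1)$ by
$$[x,y]=\big((\ca_n\ot1)\boxtimes(1\ot\ca_n)\big)(x\ot c\ot y).$$

\begin{lemma}\label{inner}
Let $x,y\in\cS$ have degree $(n,n)$, and assume that $x=(1\ot f_{n-1})x$. Let $x',y'\in\cS$ have type $m\ge1$. Then
$$\big([x,y],[x',y']\big)=\begin{cases}(x,x')(y,y')/D_{n-1}^2&\text{if }m=n,\\ 0&\text{if }m\ne n.\end{cases}$$
\end{lemma}

\begin{proof}
Write $\langle x,x'\rangle=\sum\sigma\boxtimes\sigma'$ and $\langle y,y'\rangle=\sum\rho\boxtimes\rho'$. By freeness, the number
$$\tau\big(x_{\alpha\beta}c_{ef}y_{\gamma\eta}\,(x'_{\alpha'\beta'}c_{e'f'}y'_{\gamma'\eta'})^*\big)$$
vanishes unless $e=e'$ and $f=f'$. In that case it equals
$$(d_{se}d_{tf})^{-1}\,\tau(x_{\alpha\beta}x'^*_{\alpha'\beta'})\,\tau(y_{\gamma\eta}y'^*_{\gamma'\eta'}).$$
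Since $t\alpha=se$ and $s\eta=tf$, formula \eqref{schur} gives
$$\langle x\ot c\ot y,\,x'\ot c\ot y'\rangle=\sum(\sigma\ot1\ot\rho)\boxtimes(\sigma'\ot1\ot\rho').$$
Hence $([x,y],[x',y'])$ is the sum of the products
\begin{multline}\label{closed}
\tr\big((\ca_n\ot1)(\sigma\ot1\ot\rho)(\cu_m\ot1)\big)\\
\times\tr\big((1\ot\ca_n)(\sigma'\ot1\ot\rho')(1\ot\cu_m)\big).
\end{multline}

We may assume that $\sigma'=(1\ot f_{n-1})\sigma'f_m$. Compute the second trace in \eqref{closed} by closing the strand on the left. We see that it depends only on the element obtained from $\sigma'$ by closing its first strand. This element lies in $f_{n-1}T(m-1,n-1)f_{m-1}$, which is zero for $m\ne n$.

Let $m=n$. Since $T(n,n)f_n=\BC f_n$, we have $\langle x,x'\rangle=(x,x')D_n^{-2}f_n\boxtimes f_n$, and similarly for $y,y'$. Substitute $f_n$ for $\sigma,\sigma',\rho,\rho'$ in \eqref{closed}. In each factor, slide one of the two projectors around the arcs. Each factor then becomes
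$$\tr\big((f_n\ot1)(1\ot f_n)\big)=D_n^2/D_{n-1},$$
and the formula follows.
\end{proof}

Define a linear map $\Theta$ on arrays of degree $(1,1)$, and endomorphisms $Q$ of $WV$ and $P$ of $VW$, by
$$\Theta h=a\bar h^*a,\qquad Q=a\bar a^*,\qquad P=\bar a^*a .$$
Note that $\Tr Q=\Tr P=(a,\bar a)$. Apply the above construction to the regular set of Proposition \ref{fusion}, and put
$$h_n=\frac{D_{n-1}}{D_n}\,[x_n,y_n],\qquad1\le n\le L .$$

\begin{lemma}\label{matrix}
{\em (i)} $(\Theta h_n,h_m)=0$ for $m\ne n+1$, and
$$(\Theta h_n,h_{n+1})=\mu_{n+1}\mu'_{n+1}(1-D_n^{-2}).$$

{\em (ii)} $(Qh_n,h_m)=(h_nP,h_m)=0$ for $m\ne n$, and
$$\re(Qh_n,h_n)=\re(h_nP,h_n)=\mu .$$
\end{lemma}

\begin{proof}
(i) By \eqref{triple}, $\Theta h=((\ca\ot1)\boxtimes(1\ot\ca))(a\ot h\ot a)$. Hence $\Theta[x,y]=[a\ot x,y\ot a]$. Lemma \ref{inner} gives the vanishing, and it also gives
$$(\Theta h_n,h_{n+1})=\frac{D_{n-1}}{D_{n+1}}\cdot\frac{D_{n+1}^2\,\mu_{n+1}\mu'_{n+1}}{D_n^2}.$$
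It remains to use \eqref{D}.

(ii) The output strand of $[x,y]$ is the first output strand of $x$, and its input strand is the last input strand of $y$. Hence $Q[x,y]=[(Q\ot1)x,y]$ and $[x,y]P=[x,y(1\ot P)]$. Further,
$$((Q\ot1)x_n,x_n)=\Tr\big((Q\ot1)f_n\big)=D_n\delta^{-1}\Tr Q,$$
and in the same way $(y_n(1\ot P),y_n)=D_n\delta^{-1}\Tr P$. Since $\|x_n\|^2=\|y_n\|^2=D_n$, the claim follows from Lemma \ref{inner}.
\end{proof}

\subsection{Deformations}
We now prove Theorem \ref{solution}.

1) \emph{The function $\mu$ attains its maximum.} Consider all regular unitary arrays of degree $(1,1)$ over all embeddable algebras, and take a sequence along which $\mu$ tends to its supremum. The entries are contractions. So, after passing to a subsequence, all joint $*$-moments of the entries and the projections $p_{ij}$ converge. The limit is a regular unitary array $a$ over an embeddable algebra. The term of the series $(a,\bar a)$ with index $(e,f)$ is at most $\delta^2d_{se}^2d_{sf}^2$ in absolute value, and these bounds are summable. Hence $\mu(a)$ equals the supremum. We fix this $a$.

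2) \emph{The second variation.} For a given $L$ put
$$h=\sum_{n=1}^L(-1)^nh_n,\qquad g=ah^*a,\qquad k=h-g .$$
The operator $a^*k=a^*h-h^*a$ is bounded and skew-adjoint. Hence for real $\theta$ the array
$$a_\theta=a\exp(\theta a^*k)=a+\theta k-\tfrac12\theta^2kk^*a+O(\theta^3)$$
is unitary. It is regular by Lemma \ref{closure} and \eqref{triple}, and it is defined over an embeddable algebra. So $\mu(a_\theta)\le\mu(a)$. Taking the coefficient of $\theta^2$ and using \eqref{bar}, we obtain
$$\re(k,\bar k)\le\re(kk^*a,\bar a).$$

Multiplication of the circular variables in $c$ by a number $\zeta$ of modulus $1$ extends to a trace preserving automorphism fixing $a$ and all $x_n,y_n$. It multiplies $h$ by $\zeta$ and $g$ by $\bar\zeta$. Only the terms which do not depend on $\zeta$ contribute to the two sides of our inequality. Thus
$$(k,\bar k)=-2(g,\bar h)=-2\Tr(\bar h^*ah^*a)=-2(\Theta h,h),$$
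$$(kk^*a,\bar a)=(hh^*a,\bar a)+(ah^*h,\bar a)=(Qh,h)+(hP,h).$$
By Lemma \ref{matrix}, the inequality becomes
\begin{equation}\label{second}
\sum_{n=1}^{L-1}\mu_{n+1}\mu'_{n+1}(1-D_n^{-2})\le L\mu .
\end{equation}

3) \emph{The maximum equals $1$.} The condition $\delta\ge2\sqrt2$ means that $|q|\le\sqrt2-1$, that is, $q^2/(1-|q|)^2\le1/2$. So Proposition \ref{fusion} gives $\mu_n,\mu_n'\ge(1+\mu)/2\ge0$. Divide \eqref{second} by $L$ and let $L\to\infty$. Since $D_n\to\infty$, we get
$$\Big(\frac{1+\mu}2\Big)^2\le\mu .$$
This says that $(1-\mu)^2\le0$. Hence $\mu=1$ and $a=\bar a$, which proves Theorem \ref{solution}. \qed

\section{Subfactors}

In Subsections 4.1 and 4.2 we prove Theorem \ref{subfactor}. Put $\delta=\sqrt\lambda$, and fix a $\delta$-graph given by Lemma \ref{graph}.

\subsection{Approximate solutions}
Fix projections $p_{ij}\in R$ of trace $d_id_j$, and let $W$ be the corresponding graded $R$-module. Let $G_k=\prod_{i,j}\End((V^k)_{ij})$ be the algebra of bounded graded endomorphisms of $V^k$, and let $\pi$ be the orthogonal projection of $G_k$ onto $T(k,k)$.

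\begin{proposition}\label{approx}
For every $m\ge1$ there is a unitary array $a_m$ of degree $(1,1)$ over $R$ such that $\|a_m-\bar a_m\|\le2^{-m}$ and
\begin{equation}\label{mix}
\big|(a_m^{\ot k}z,\ z'a_m^{\ot k})\big|\le\|\pi z\|\,\|z'\|+2^{-m}
\end{equation}
for all $k\le m$ and all contractions $z,z'\in G_k$.
\end{proposition}

\begin{proof}
For a unitary array $a$ of degree $(1,1)$ put $F_a(z,z')=(a^{\ot k}z,z'a^{\ot k})$. Then $|F_a(z,z')|\le\|z\|\,\|z'\|$. Let $u$ be the solution given by Theorem \ref{solution}, and write $\langle u^{\ot k},u^{\ot k}\rangle=\sum_r\sigma_r\boxtimes\sigma_r'$. By \eqref{schur},
$$F_u(z,z')=\sum_r\Tr(z\sigma_r^{\,t})\Tr(\sigma_r'z'^*).$$
The transposes $\sigma_r^{\,t}$ lie in $T(k,k)$. Hence $|F_u(z,z')|=|F_u(\pi z,z')|\le\|\pi z\|\,\|z'\|$.

Embed the algebra of coefficients of $u$ into $R^\omega$. Projections of equal trace in $R^\omega$ are equivalent, so we may assume that $u$ is defined with respect to our fixed projections $p_{ij}\in R$. Each component of $u$ is then a finite matrix over $R^\omega$ which is a partial isometry between two projections defined over $R$. It lifts to a sequence of partial isometries over $R$ between the same two projections. In this way we obtain unitary arrays $a^{(n)}$ over $R$ whose entries represent those of $u$.

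By the summable bound of Subsection 3.3, $\|a^{(n)}-\overline{a^{(n)}}\|\to0$ along $\omega$. Also, $F_{a^{(n)}}(z,z')\to F_u(z,z')$ when $z$ and $z'$ have finitely many nonzero components. Such elements are dense in the set of contractions in $G_k$ for the norm $\|\cdot\|$. This set is compact, and the forms $F_a$ are equicontinuous on it. So the convergence is uniform on contractions, and we can take $a_m=a^{(n)}$ for a suitable $n$.
\end{proof}

\subsection{The tower}
We follow Ocneanu's construction of string algebras (see \cite{EK}), using the arrays $a_m$ in place of a connection.

1) \emph{The algebras.} Fix a vertex $o$. For $m\ge1$ and $k\ge0$, the space $(W^mV^k)_{oj}$ is a module of dimension $\delta^kd_od_j$ over the factor $R^{\ot m}$. Put
$$A_{m,k}=\prod_{j\in I}\End_{R^{\ot m}}\big((W^mV^k)_{oj}\big),\qquad
\tau(y)=\delta^{-k}d_o^{-1}\sum_jd_j\Tr_{R^{\ot m}}(y_j).$$
Then $A_{m,k}$ is a direct product of hyperfinite II$_1$ factors, and $\tau$ is a faithful normal tracial state on it. We write $\|y\|_2=\tau(y^*y)^{1/2}$. There are inclusions
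$$A_{m,k}\to A_{m,k+1},\qquad y\mapsto y\ot1_V,$$
$$A_{m,k}\to A_{m+1,k},\qquad y\mapsto(1\ot a_{m+1}^{\ot k})(y\ot1_W)(1\ot a_{m+1}^{\ot k})^* .$$
They preserve $\tau$, by the two conditions in the definition of a $\delta$-graph. They commute with each other, because $a^{\ot(k+1)}=(a^{\ot k}\ot1)(1\ot a)$ and $a$ is unitary. Let $M_k$ be the von Neumann algebra generated by $\bigcup_mA_{m,k}$ in the representation defined by $\tau$. We obtain hyperfinite algebras $M_0\subset M_1\subset\cdots$ of type II$_1$.

2) \emph{Each $M_k$ is a factor.} For $z\in M_k$ let $z_m$ be its conditional expectation onto $A_{m,k}$. Then $\|z-z_m\|_2\to0$ and
\begin{equation}\label{mart}
\|z_m\|_2^2=\tau(z_{m+1}^*z_m).
\end{equation}
If $z$ is central, then $z_m$ is central in $A_{m,k}$. The $j$-th minimal central projection of $A_{m,k}$ has trace $d_j^2$, and its product with the $j'$-th minimal central projection of $A_{m+1,k}$ has trace $d_j^2d_{j'}^2$. So \eqref{mart} gives $\|z_m\|_2^2=|\tau(z)|^2$, and $z$ is a scalar.

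3) \emph{Jones projections.} For $k\ge1$ let $e_{m,k}\in A_{m,k+1}$ be the projection $\delta^{-1}\cu\ca$ acting on the last two strands. The conditional expectation $E_k:A_{m,k+1}\to A_{m,k}$ is given by closing the last strand and dividing by $\delta$. The zigzag relations show that $e=e_{m,k}$ satisfies
\begin{equation}\label{markov}
eye=E_{k-1}(y)e,\qquad E_k(e)=\delta^{-2},\qquad y'e=\delta^2E_k(y'e)e
\end{equation}
for $y\in A_{m,k}$ and $y'\in A_{m,k+1}$.

Let $a=a_{m+1}$. By \eqref{cup},
$$\|(a\ot a)\cu-\cu\|=\|a\bar a^*-1\|=\|a-\bar a\| .$$
The maps $\delta^{-1/2}(a\ot a)\cu$ and $\delta^{-1/2}\cu$ are isometries, so the distance between their range projections is at most $2\delta^{-1/2}\|a-\bar a\|$. Now $a^{\ot(k+1)}=(a^{\ot(k-1)}\ot1)(1\ot a^{\ot2})$, and the first factor does not touch the last two strands. It follows that
$$\|e_{m,k}-e_{m+1,k}\|_2\le2\delta^{-3/2}\|a-\bar a\|\le2^{-m}.$$
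Hence, as $m\to\infty$, the projections $e_{m,k}$ converge to a projection $e_k\in M_{k+1}$.

If $y_m\in A_{m,k+1}$ and $y_m\to y$ in $\|\cdot\|_2$, then $E_k(y_m)$ tends to the conditional expectation of $y$ onto $M_k$. So the relations \eqref{markov} pass to the limit. They hold for $e=e_k$, $y\in M_k$, $y'\in M_{k+1}$, with $E_k$ the expectation onto $M_k$.

By these relations, the map $y\mapsto\delta ye_k$ extends to a unitary $L^2(M_k)\to L^2(M_{k+1})e_k$. This unitary commutes with the left action of $M_k$ and carries the projection onto $L^2(M_{k-1})$ to left multiplication by $e_k$. Moreover, $M_ke_kM_k$ spans a nonzero ideal of the factor $M_{k+1}$, so $M_k$ and $e_k$ generate $M_{k+1}$. Thus $M_{k+1}$ is the basic construction for $M_{k-1}\subset M_k$. In other words, $(M_k)$ is a Jones tower, and
$$[M_1:M_0]=\tau(e_1)^{-1}=\delta^2=\lambda .$$

4) \emph{Relative commutants.} Let $z\in M_0'\cap M_k$ be a nonzero contraction. Then $z_m\in A_{m,0}'\cap A_{m,k}$. Since
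$$(W^mV^k)_{oj}=\bigoplus_i(W^m)_{oi}\ot(V^k)_{ij}$$
and each $(W^m)_{oi}$ is a nonzero module over a factor, this commutant is $1\ot G_k$. We regard $z_m$ as a contraction in $G_k$. On elements $1_{W^m}\ot y$, where $y$ is an endomorphism of $V^k$ or of $WV^k$, the trace $\tau$ equals $\delta^{-k}\Tr y$. So for $m\ge k$ formulas \eqref{mart} and \eqref{mix} give
$$\|z_m\|_2^2=\delta^{-k}\big(a_{m+1}^{\ot k}z_m,\ z_{m+1}a_{m+1}^{\ot k}\big)\le\|\pi z_m\|_2\,\|z_{m+1}\|_2+2^{-m}.$$
Since $\|z_m\|_2\to\|z\|_2$, it follows that $\|\pi z_m\|_2\to\|z\|_2$, and hence $\|z_m-\pi z_m\|_2\to0$.

The space $T(k,k)$ is finite dimensional, so a subsequence of $\pi z_m$ converges to some $\sigma\in T(k,k)$. The image of $\sigma$ in $A_{m,k}$ is a polynomial in $e_{m,1},\dots,e_{m,k-1}$ whose coefficients do not depend on $m$. Therefore $z$ is the same polynomial in $e_1,\dots,e_{k-1}$. This proves Theorem \ref{subfactor}. \qed

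\subsection{An example}
Consider the graph with one vertex and $n\ge3$ loops $e=\bar e$, for which $\delta=n$. A unitary solution of \eqref{main} is then a unitary $n\times n$ matrix with self-adjoint entries. These are the defining relations of the free orthogonal quantum group $O_n^+$.

\begin{corollary}
For every $n\ge3$, the algebra $L^\infty(O_n^+)$ with its Haar trace embeds into $R^\omega$.
\end{corollary}

\begin{proof}
Let $u$ be the solution given by Theorem \ref{solution}. By regularity, the matrix $\langle u^{\ot k}\rangle$ vanishes on the orthogonal complement of $T(0,k)$ in $(\BC^n)^{\ot k}$. By \eqref{cup}, it is the identity on $T(0,k)$. So it is the orthogonal projection onto $T(0,k)$, which is the matrix of $k$-th moments of the Haar trace \cite{BaC}.
\end{proof}

For $n\ge4$ this was proved in \cite{BCV} by means of quantum subgroups.

\begin{remark}
The bound $\delta\ge2\sqrt2$ was used only in Lemma \ref{graph} and in step 3) of Subsection 3.3. Graphs with a positive $\ell^2$ eigenvector also exist for many smaller $\delta$. For any of them, a regular unitary solution of \eqref{main} over an embeddable algebra would give an irreducible subfactor of $R$ of index $\delta^2$. We do not know whether such a solution always exists.
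\end{remark}

\end{document}
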